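\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbf A}
\newcommand{\Ad}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
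\newcommand{\N}{\mathrm N}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\mult}{mult}

\title[The Sarnak--Xue Conjecture and Large Systoles]{The Sarnak--Xue Conjecture and Large Systoles for Unitary Groups of Division Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sarnak and Xue (1991) conjectured a bound for the number of small elements in a congruence subgroup of an arithmetic lattice, and a matching bound for the multiplicities of non-tempered representations. They proved both for $\SL_2(\mathbb R)$ and $\SL_2(\C)$. We prove both, for every $n\ge2$ and for arbitrary level, for the cocompact lattices in $\SU(n,1)$ defined by division algebras with unitary involution. In particular, the associated complex hyperbolic manifolds satisfy the density hypothesis for small eigenvalues of the Laplacian. We also show that these manifolds have systole at least $\frac{n+1}{n(n+2)}\log\vol-O(1)$. No sequence of closed complex hyperbolic $n$-manifolds can exceed the constant $\frac1n$, so this is asymptotically optimal as $n\to\infty$. Both results rest on comparing the divisibility of a nonzero reduced norm with its size. This is an arithmetic form of the degree argument by which Santonastaso and Zhou obtained maximum Hermitian codes from skew polynomial rings.
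\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a cocompact arithmetic lattice in a simple Lie group $G$, and let $\Gamma(\fq)$ run through its principal congruence subgroups. Two basic questions about this family are how many elements of $\Gamma(\fq)$ can move a point of the symmetric space by a short distance, and how often a non-tempered representation can occur in $L^2(\Gamma(\fq)\backslash G)$. DeGeorge and Wallach \cite{DW} showed that information on the first question gives information on the second.

Sarnak and Xue \cite{SX} proposed an answer to both. We state it for $G=\SU(n,1)$, acting on complex hyperbolic space $\HH$. The curvature is normalized to lie in $[-4,-1]$, so that a ball of large radius $R$ has volume comparable to $e^{2nR}$. Let $V_\fq$ be the volume of $M_\fq=\Gamma(\fq)\backslash\HH$. The counting conjecture is
\begin{equation}\label{eq:SX-count}
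\bigl|\{\gamma\in\Gamma(\fq):\dist(x,\gamma x)\le R\}\bigr|\ll_\eps \frac{e^{(2n+\eps)R}}{V_\fq}+e^{nR}.
\end{equation}
For an irreducible unitary representation $\pi$ of $G$, let $p(\pi)$ be the infimum of the $p\ge2$ such that the matrix coefficients of $\pi$, at vectors finite under a maximal compact subgroup, lie in $L^p(G)$. The multiplicity conjecture is
\begin{equation}\label{eq:SX-mult}
\mult(\pi,\Gamma(\fq))\ll_{\pi,\eps}V_\fq^{2/p(\pi)+\eps}.
\end{equation}
Bounds of this type replace the Ramanujan conjecture in many applications; see \cite{GK}.

The analogues of these conjectures for $\SL_2(\mathbb R)$ and $\SL_2(\C)$ were proved in \cite{SX}, together with a weaker estimate for $\SU(2,1)$. Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} treated products of these two groups, and Assing and Blomer \cite{AB} treated principal congruence subgroups of $\SL_n(\Z)$ by means of the Kuznetsov formula. For unitary groups, strong bounds have been deduced from the endoscopic classification when $\pi$ is cohomological \cite{MS,DG}. They do not cover the spherical complementary series, which governs the small eigenvalues of the Laplacian. To our knowledge, \eqref{eq:SX-count} and \eqref{eq:SX-mult} were not known in full for any cocompact lattice in $\SU(n,1)$ with $n\ge2$.

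The first purpose of this paper is to prove them for an important class of lattices, present in every dimension. Let $D$ be a division algebra of degree $m=n+1$ over a CM field, with an involution of the second kind that has signature $(n,1)$ at one infinite place and is definite at the others. The unitary elements of reduced norm one in an order of $D$ form a cocompact lattice in $\SU(n,1)$, which we call a lattice of \emph{division type}. For such a lattice, and for all but finitely many ideals $\fq$, we prove the following.
\begin{itemize}
\item Uniformly in $x\in\HH$ and $R\ge0$,
\[
\bigl|\{\gamma\in\Gamma(\fq)\setminus\{1\}:\dist(x,\gamma x)\le R\}\bigr|\ll_\eps \frac{e^{(2n+\eps)R}}{V_\fq}.
\]
Thus \eqref{eq:SX-count} holds with its second term replaced by $1$.
\item The bound \eqref{eq:SX-mult} holds for every $\pi$.
\item For $0\le s\le n$, the Laplacian of $M_\fq$ has $O_\eps(V_\fq^{1-s/n+\eps})$ eigenvalues in $[0,n^2-s^2]$.
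\end{itemize}

We next consider the systole, the length of a shortest closed geodesic. Every closed complex hyperbolic $n$-manifold satisfies $\sys\le\frac1n\log\vol+O_n(1)$. Buser and Sarnak \cite{BS} showed that congruence surfaces reach two thirds of the corresponding bound, and the same fraction is reached by hyperbolic $3$-manifolds \cite{KSV}. For lattices in $\SU(n,1)$ defined by Hermitian forms over a field, the trace argument of these papers gives the constant $\frac2{n(n+2)}$ in our normalization; see \cite{Kim}. This is a fraction $\frac2{n+2}$ of the upper bound. For lattices of division type we obtain
\[
\sys(M_\fq)\ge\frac{n+1}{n(n+2)}\log V_\fq-O(1),
\]
a fraction $\frac{n+1}{n+2}$ of the upper bound. This exceeds two thirds for every $n\ge2$ and tends to $1$. For the girth of regular graphs, the fraction two thirds was also passed recently; see \cite[Lemma 5]{KR} and the reference given there.

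Our starting point is the work of Santonastaso and Zhou \cite{SZ} on Hermitian rank-metric codes. They place a Hermitian space inside a quotient of a skew polynomial ring by a self-reciprocal central polynomial, which is a central simple algebra with unitary involution. An element of small rank must share a large divisor with that polynomial, and a nonzero element of small degree cannot do so. Over $\Q$ the same quotient can be a division algebra, and it then defines a lattice of division type. The degree is replaced by the displacement, and the divisor by the level. For $1\ne\gamma\in\Gamma(\fq)$, the reduced norm of $\gamma-1$ is nonzero and divisible by $\fq^m$, so it cannot be small. This gives the systole bound at once. It also shows that the possible characteristic polynomials are no more numerous than their volume predicts, which is the main step towards the count.

The other ingredients are due to others. The simplifying effect of a division algebra on the trace formula of a unitary group was exploited by Kottwitz \cite{Kottwitz}. Bounding conjugacy classes one trace at a time is the method of \cite{FHMM}, and the normalization of orbital integrals by the characteristic polynomial map is that of Frenkel, Langlands and Ng\^o \cite{FLN}. To bound these integrals uniformly in the prime and in the level, we apply theorems of Aizenbud and Avni \cite{AA} and of Cluckers, Glazer and Hendel \cite{CGH} to a family in which the level is a coordinate. We do not prove the conjectures for the other arithmetic lattices in $\SU(n,1)$; see Remark~\ref{rem:limits}.

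\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects facts on complex hyperbolic space and on $p$-adic volumes of fibres. Section~\ref{sec:algebras} defines the lattices and constructs examples from skew polynomial rings. Section~\ref{sec:norms} proves the systole bound and counts characteristic polynomials. Section~\ref{sec:local} bounds the local densities attached to one polynomial. Section~\ref{sec:density} combines these estimates and proves the conjectures.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$ and $m=n+1$. Implied constants may depend on the lattice, on $\eps$, and on a representation $\pi$ when one is present, but never on the level.

\subsection{Complex hyperbolic space}
We refer to \cite{Goldman} for this subsection. Equip $\C^m$ with the Hermitian form
\[
\langle x,y\rangle=x_0\bar y_n+x_n\bar y_0+\sum_{i=1}^{n-1}x_i\bar y_i,
\]
and let $G=\SU(n,1)$ be its special unitary group. The space $\HH$ is the set of negative lines, with
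\[
\cosh\dist(x,y)=\frac{|\langle x,y\rangle|}{\sqrt{\langle x,x\rangle\langle y,y\rangle}}.
\]
A ball $B(x,r)$ has volume proportional to $\sinh^{2n}r$. We take the line through $(1,0,\ldots,0,-1)$ as base point $o$.

Put $a_\ell=\diag(e^\ell,1,\ldots,1,e^{-\ell})$. An element $\gamma\in G$ is \textbf{loxodromic} if it is conjugate to
\begin{equation}\label{eq:lox}
\diag(u_0,u_1,\ldots,u_{n-1},u_0)\,a_\ell,\qquad |u_i|=1,\quad\ell>0.
\end{equation}
Its minimal displacement is then $\ell(\gamma):=\ell$. Every other element has all its eigenvalues on the unit circle, and we put $\ell(\gamma):=0$. In all cases $\ell(\gamma)\le\dist(x,\gamma x)$ for every $x$.

Let $\cN\subset G$ be the group of matrices
\[
\nu(w,z)=\begin{pmatrix}1&-\bar w^\top&-\frac12|w|^2+iz\\0&I&w\\0&0&1\end{pmatrix},\qquad w\in\C^{n-1},\ z\in\mathbb R.
\]
Its Haar measure is $dw\,dz$, and conjugation by $a_\ell$ multiplies this measure by $e^{2n\ell}$. Direct computation gives
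\begin{equation}\label{eq:horo}
\cosh\dist\bigl(o,a_\ell\nu(w,z)o\bigr)=\Bigl|\cosh\ell+\tfrac12e^\ell\bigl(\tfrac12|w|^2-iz\bigr)\Bigr|.
\end{equation}

\begin{lemma}\label{lem:balls}
Let $r\ge1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For $x,y\in\HH$, one has $\vol(B(x,r)\cap B(y,r))\ll e^{2nr-n\dist(x,y)}$.
\item Let $0\le s\le n$. Integration over balls of radius $r$ acts on eigenfunctions of the Laplacian with eigenvalue $n^2-s^2$ by a scalar $h_r(s)\gg e^{(n+s)r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $c$ be the midpoint of $x$ and $y$. The curvature is at most $-1$, so every $z$ in the intersection satisfies
\[
\cosh\dist(z,c)\,\cosh\bigl(\tfrac12\dist(x,y)\bigr)\le\cosh r.
\]
Hence the intersection lies in the ball of radius $r-\frac12\dist(x,y)+\log4$ about $c$.

(ii) The scalar is the integral of the spherical function $\varphi_s$ over $B(o,r)$; see \cite[Chapter IV]{Helgason}. In the unit ball model,
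\[
\varphi_s(y)=\int_{|b|=1}\left(\frac{(1-|y|^2)^{1/2}}{|1-y\cdot\bar b|}\right)^{n+s}db>0.
\]
Let $|y|=\tanh u$ with $u>0$. The points $b$ with $|1-y\cdot\bar b/|y||\le e^{-2u}$ form a set of measure $\gg e^{-2nu}$, on which the quotient in brackets is $\gg e^u$. So $\varphi_s(y)\gg e^{(s-n)u}$. Integrating over $r-1\le u\le r$ proves the claim.
\end{proof}

\subsection{Volumes of fibres}
A morphism of smooth varieties in characteristic zero is \textbf{(FRS)} if it is flat and its geometric fibres are reduced with rational singularities. This property can be checked over $\C$ and is preserved by products and by base change. We need one example.

\begin{theorem}[see \cite{Kostant,Hesselink}]\label{thm:chevalley}
The map $M_m(\C)\to\C^m$ that sends a matrix to its characteristic polynomial is (FRS).
\end{theorem}

Flatness and normality of the fibres are due to Kostant. Hesselink proved that nilpotent cones have rational singularities, and every fibre is \'etale locally a product of nilpotent cones and a smooth variety.

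\begin{theorem}[see {\cite[Theorem A]{CGH}, \cite[Theorem 3.4]{AA}}]\label{thm:FRS}
Let $Y\subseteq\A^a$ be a smooth, geometrically irreducible affine variety over $\Q$, and let $\phi:Y\to\A^b$ be (FRS). Fix models of $Y$ and $\phi$ over the integers localized at finitely many primes.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is a constant $C$ such that, for all large primes $p$ and all $k\ge1$, each fibre of $Y(\Z/p^k)\to(\Z/p^k)^b$ has at most $Cp^{k(\dim Y-b)}$ elements.
\item For each prime $p$, the push-forward under $\phi$ of a smooth compactly supported measure on $Y(\Q_p)$ has a continuous density.
\end{enumerate}
\end{theorem}

If $\omega$ is a top-degree form on $Y$, we write $\omega/\phi$ for the form induced on a smooth fibre by dividing by $d\phi_1\wedge\cdots\wedge d\phi_b$. We write $|\omega|_v$ for the measure defined by $\omega$ over a local field \cite{Weil}, giving the ring of integers volume $1$ in the non-archimedean case.

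\begin{corollary}\label{cor:fibres}
In the situation of Theorem~\ref{thm:FRS}, let $\omega$ be a regular top-degree form on $Y$. There is a constant $C$ such that
\[
\int_{\phi^{-1}(y)\cap\Z_p^a}|\omega/\phi|_p\le C
\]
for every prime $p$ and every $y\in\Q_p^b$ over which $\phi$ is smooth.
\end{corollary}

\begin{proof}
The integral is the limit of $|\omega|_p(\phi^{-1}(B)\cap\Z_p^a)/\vol(B)$ as the ball $B$ shrinks to $y$. For large $p$, the model of $Y$ is smooth over $\Z_p$, and $\phi$ and $\omega$ are integral. Each residue class modulo $p^k$ in $Y(\Z_p)$ then has measure at most $p^{-k\dim Y}$, and (i) bounds the quotient. For each of the finitely many other primes, the restriction of $|\omega|_p$ to $Y(\Q_p)\cap\Z_p^a$ is dominated by a smooth compactly supported measure, and (ii) applies.
\end{proof}

\section{Division algebras with unitary involution}\label{sec:algebras}

\subsection{Lattices of division type}
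Let $\F$ be a totally real field of degree $d$, and let $\E$ be a totally imaginary quadratic extension of $\F$, with conjugation $x\mapsto\bar x$. Let $D$ be a central \emph{division} algebra of degree $m$ over $\E$, with an involution $a\mapsto a^*$ that induces conjugation on $\E$. At each real place $v$ of $\F$ we have $D\otimes_\F\F_v\cong M_m(\C)$, and $*$ is the adjoint for a Hermitian form. We assume that this form has signature $(n,1)$ at one place $v_0$ and is definite at the others.

Consider the algebraic groups over $\F$
\[
\bU=\{a\in D:aa^*=1\},\qquad\bG=\{a\in\bU:\Nrd(a)=1\},
\]
and identify $\bG(\F_{v_0})$ with $G$. Fix an $\cO_\E$-order $\cO$ of $D$ that is stable under $*$.

\begin{definition}
The group $\Gamma:=\bG(\F)\cap\cO$ is a \textbf{lattice of division type}. For a nonzero ideal $\fq\subseteq\cO_\F$, its \textbf{principal congruence subgroup} of level $\fq$ is
\[
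\Gamma(\fq):=\{\gamma\in\Gamma:\gamma-1\in\fq\cO\}.
\]
\end{definition}

Since $D$ has no nonzero nilpotent elements, $\bG$ is anisotropic. Hence $\Gamma$ is a cocompact lattice in $G$ \cite[Theorem 4.12]{PR}. From now on we write $Q:=\N\fq$ and assume that $Q>2^d$, which excludes finitely many ideals.

Fix nonzero invariant top-degree forms $\omega_\bU$ and $\omega_\bG$ over $\F$, and an element $0\ne\delta\in\cO_\E$ with $\bar\delta=-\delta$. Choose a positive integer $N$ with the following properties.
\begin{itemize}
\item It is divisible by $(2\delta)^m$, by $\disc\E$, and by all positive integers up to the Minkowski bound of $\F$.
\item Away from $N$, the order $\cO$ is an Azumaya algebra, so that $\bU$ and $\bG$ have reductive models, and $\omega_\bU,\omega_\bG$ generate the top-degree forms on these models.
\end{itemize}
Let $\eta$ be the quadratic character of $\E/\F$. For a prime $\fp\nmid N$ with residue field $k_\fp$, we have
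\begin{equation}\label{eq:orders}
\kappa_\fp:=\frac{|\bG(k_\fp)|}{\N\fp^{m^2-1}}=\prod_{i=2}^m\Bigl(1-\frac{\eta(\fp)^i}{\N\fp^i}\Bigr),\qquad
|\bU(k_\fp)|=(\N\fp-\eta(\fp))\,|\bG(k_\fp)|.
\end{equation}
The product of the $\kappa_\fp$ converges absolutely.

\begin{lemma}\label{lem:volume}
We have $V_\fq\ll Q^{m^2-1}$.
\end{lemma}

\begin{proof}
The group $\Gamma/\Gamma(\fq)$ embeds in the product, over $\fp^k\,\|\,\fq$, of the reductions of $\bG(\F_\fp)\cap\cO_\fp$ modulo $\fp^k$. For $\fp\nmid N$, the factor has order $\kappa_\fp\N\fp^{k(m^2-1)}$ by smoothness. For each of the finitely many $\fp\mid N$, it has order $O(\N\fp^{k(m^2-1)})$, since $\bG(\F_\fp)\cap\cO_\fp$ is a compact $\F_\fp$-analytic manifold of dimension $m^2-1$.
\end{proof}

\subsection{Examples from skew polynomial rings}
The algebras with involution of \cite[Section 3]{SZ} are defined over finite fields, where they split. The same definition over $\Q$ gives lattices of division type.

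\begin{proposition}\label{prop:examples}
Lattices of division type exist for every $n\ge2$.
\end{proposition}

\begin{proof}
Let $\LL/\Q$ be a totally real cyclic extension of degree $m$, with Galois group generated by $\sigma$. By the Chebotarev theorem, there is a prime $p\equiv1\pmod4$ that is inert in $\LL$. Write $p=\varpi\bar\varpi$ in $\Z[i]$, and put $u=\varpi/\bar\varpi$. The polynomial $F(Y)=Y^2-(u+\bar u)Y+1$ is irreducible over $\Q$ and self-reciprocal. Set
\[
D:=\LL[X;\sigma]\big/\bigl(F(X^m)\bigr),\qquad X\alpha=\sigma(\alpha)X\quad(\alpha\in\LL).
\]
This is the cyclic algebra $(\LL(i)/\Q(i),\sigma,u)$. At $\varpi$, the extension $\LL(i)/\Q(i)$ is unramified of local degree $m$, and $u$ has valuation $1$. So the completion of $D$ at $\varpi$ is a division algebra, and hence so is $D$.

As $F$ is self-reciprocal, the rule $\Theta(\alpha X^j)=X^{-j}\alpha$ defines an involution of $D$, which sends $u=X^m$ to $\bar u$. Embed $D$ in $M_m(\C)$ by sending $\alpha\in\LL$ to the diagonal matrix of its conjugates, and $X$ to a cyclic permutation matrix multiplied by an $m$-th root of $u$. Then $\Theta$ becomes the conjugate transpose. Choose $\alpha_0\in\LL$ with exactly one negative conjugate. The involution $a^*=\alpha_0^{-1}\Theta(a)\alpha_0$ has signature $(n,1)$.
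\end{proof}

\section{Reduced norms and characteristic polynomials}\label{sec:norms}

For $\gamma\in\bG(\F)$, let $f_\gamma(x):=\Nrd(x-\gamma)\in\E[x]$ be its reduced characteristic polynomial. Suppose that $\gamma\in\Gamma(\fq)$. Locally at each prime, $\gamma-1$ is an integral element multiplied by a generator of $\fq$. Therefore
\begin{equation}\label{eq:divisibility}
f_\gamma(x)=(x-1)^m+\sum_{j=1}^mc_j(x-1)^{m-j},\qquad c_j\in\fq^j\cO_\E.
\end{equation}

\subsection{The systole}

\begin{lemma}\label{lem:gap}
Let $1\ne\gamma\in\Gamma(\fq)$. Then
\[
e^{\ell(\gamma)}\ge(Q/2^d)^m>1.
\]
In particular $\gamma$ is loxodromic. Moreover, $f_\gamma$ is irreducible over $\E$.
\end{lemma}

\begin{proof}
Since $D$ is a division algebra, $c_m=\Nrd(1-\gamma)$ is nonzero. By \eqref{eq:divisibility},
\[
Q^{2m}\le\N_{\E/\Q}(c_m)=\prod_{v\mid\infty}|\det(1-\gamma_v)|^2,
\]
where $v$ runs through the real places of $\F$ and $\gamma_v\in M_m(\C)$ is the image of $\gamma$. For $v\ne v_0$, all eigenvalues of $\gamma_v$ have modulus $1$, so $|\det(1-\gamma_v)|\le2^m$. At $v_0$, at most one eigenvalue has modulus greater than $1$, and that modulus is $e^{\ell(\gamma)}$. So $|\det(1-\gamma_{v_0})|\le2^me^{\ell(\gamma)}$. This proves the inequality.

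The algebra $\E[\gamma]\subset D$ is a field, so $f_\gamma$ is a power of the irreducible minimal polynomial of $\gamma$. By \eqref{eq:lox}, it has a simple root at $v_0$. Hence it is irreducible.
\end{proof}

\begin{theorem}\label{thm:systole}
The quotient $M_\fq$ is a closed manifold, and
\[
\sys(M_\fq)\ge(n+1)\log(Q/2^d)\ge\frac{n+1}{n(n+2)}\log V_\fq-O(1).
\]
Every closed complex hyperbolic $n$-manifold $M$ satisfies $\sys(M)\le\frac1n\log\vol(M)+O_n(1)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:gap}, the group $\Gamma(\fq)$ acts freely and the first inequality holds. The second follows from Lemma~\ref{lem:volume}, since $m^2-1=n(n+2)$. Finally, an open ball of radius $\frac12\sys(M)$ embeds in $M$. So $\sinh^{2n}(\frac12\sys(M))\ll_n\vol(M)$, which gives the upper bound when $\sys(M)\ge1$. Otherwise the bound is clear, as $\vol(M)$ is bounded below in terms of $n$.
\end{proof}

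\subsection{Coordinates for characteristic polynomials}
For $\gamma\in\bG(\F)$ we have $\gamma^*=\gamma^{-1}$ and $\Nrd(\gamma)=1$. Thus $f=f_\gamma$ is monic, satisfies $f(0)=(-1)^m$, and is self-reciprocal in the sense that
\begin{equation}\label{eq:reciprocal}
x^m\bar f(1/x)=(-1)^mf(x).
\end{equation}
We choose coordinates that respect both \eqref{eq:divisibility} and \eqref{eq:reciprocal}. For $2\le j\le m$, put
\[
\beta_j(y):=\begin{cases}(1+y)^{j/2},&j\text{ even},\\ \delta\,(2+y)(1+y)^{(j-1)/2},&j\text{ odd},\end{cases}
\qquad b_j(x):=(x-1)^{m-j}\beta_j(x-1).
\]
Each $b_j$ has degree less than $m$, vanishes at $0$, and vanishes at $1$ to order exactly $m-j$. So the $b_j$ form an $\E$-basis of the polynomials of degree less than $m$ that vanish at $0$. Each $b_j$ satisfies \eqref{eq:reciprocal}, and so does $(x-1)^m$. Consequently
\begin{equation}\label{eq:z}
f_\gamma(x)=(x-1)^m+\sum_{j=2}^mz_j(\gamma)\,b_j(x),\qquad z_j(\gamma)\in\F.
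\end{equation}
The same argument applies to points of $\bG$ over any $\F$-algebra. It defines a morphism $z=(z_2,\ldots,z_m):\bG\to\A^{m-1}$ over $\F$.

Let $\cP(\fq,R)$ be the set of polynomials $f_\gamma$ with $1\ne\gamma\in\Gamma(\fq)$ and $\ell(\gamma)\le R$.

\begin{proposition}\label{prop:polynomials}
The set $\cP(\fq,R)$ is empty unless $e^R\ge(Q/2^d)^m$, and
\[
|\cP(\fq,R)|\ll\frac{e^{nR}}{Q^{m(m+1)/2-1}}.
\]
\end{proposition}

\begin{proof}
The first claim is Lemma~\ref{lem:gap}, so assume that $e^R\ge(Q/2^d)^m$. Let $f_\gamma\in\cP(\fq,R)$, and compare the coefficients of $(x-1)^{m-j}$ in \eqref{eq:divisibility} and \eqref{eq:z}. We find that $c_j-\beta_j(0)z_j$ is an $\cO_\E$-linear combination of $z_{j+1},\ldots,z_m$. Here $\beta_j(0)\in\{1,2\delta\}$. Descending induction on $j$ gives $(2\delta)^{m-j+1}z_j\in\fq^j\cO_\E$, and hence $z_j\in N^{-1}\fq^j$.

The coefficients of $f_\gamma$ are at most $2^me^R$ in absolute value at $v_0$, and at most $2^m$ at the other infinite places. The $z_j$ are fixed affine functions of these coefficients. Therefore
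\[
|z_j|_{v_0}\ll e^R,\qquad|z_j|_v\ll1\quad(v\mid\infty,\ v\ne v_0).
\]
The difference of two distinct possible values of $z_j$ has norm at least $N^{-d}Q^j$ in absolute value. So the two values differ by $\gg Q^j$ at $v_0$. There are thus $O(1+e^R/Q^j)$ possible values.

Since $j\le m$, our assumption on $R$ gives $e^R/Q^j\gg1$, and the term $1$ can be dropped. Multiplying over $j=2,\ldots,m$ proves the bound.
\end{proof}

\section{Local densities}\label{sec:local}

Fix $f\in\cP(\fq,R)$, and let $C_f\subset\bG$ be the fibre of $z$ that consists of the elements with characteristic polynomial $f$. As $f$ is separable, $z$ is smooth along $C_f$ \cite{Steinberg}, and $C_f$ is a single conjugacy class over an algebraic closure. The form
\[
\omega_f:=\omega_\bG/z
\]
on $C_f$ is defined over $\F$, vanishes nowhere, and is invariant under conjugation by $\bU$.

For each place $v$ of $\F$, let $\Phi_v$ be the indicator function of the following subset of $\bG(\F_v)$:
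\begin{itemize}
\item $\{g:g-1\in\fq\cO_\fp\}$, if $v=\fp$ is finite;
\item $\{g:\dist(o,go)\le R\}$, if $v=v_0$;
\item the whole compact group, if $v$ is any other infinite place.
\end{itemize}
The \textbf{local density} of $f$ at $v$ is
\[
\theta_v(f):=\int_{C_f(\F_v)}\Phi_v\,|\omega_f|_v.
\]

\subsection{A family over the line}
To treat all levels together, we write $\gamma=1+tA$ and regard $t$ as a variable. Define a polynomial $s(t,A)$ by $\Nrd(1+tA)=1+t\,s(t,A)$, and let $\cX$ be the affine $\F$-scheme
\[
\cX:=\{(t,A)\in\A^1\times D:A+A^*+tAA^*=0,\ s(t,A)=0\}.
\]
Put $\Psi(t,A):=1+tA$. The map $(t,\Psi)$ identifies the open set $\{t\ne0\}$ of $\cX$ with $(\A^1\setminus\{0\})\times\bG$. On this set, define
\[
y_j:=t^{-j}z_j\circ\Psi,\qquad\omega:=t^{-(m^2-1)}\,dt\wedge\Psi^*\omega_\bG.
\]

\begin{lemma}\label{lem:family}
The scheme $\cX$ is smooth and geometrically irreducible. The functions $y_j$ and the form $\omega$ extend regularly to $\cX$, and the morphism
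\[
\phi=(t,y_2,\ldots,y_m):\cX\longrightarrow\A^m
\]
is (FRS).
\end{lemma}

\begin{proof}
These assertions can be checked over $\C$. There $D$ becomes $M_m(\C)\times M_m(\C)^{\rm op}$, with $*$ exchanging the factors. Writing $A=(A_1,A_2)$, the equations become
\[
A_1+A_2+tA_1A_2=0,\qquad s(t,A_1)=s(t,A_2)=0.
\]
The equation $s(t,A_1)=0$ makes $1+tA_1$ invertible. The first equation then says that $A_2=-(1+tA_1)^{-1}A_1$. For this $A_2$ we have identically $s(t,A_2)=-s(t,A_1)/\det(1+tA_1)$. Hence $\cX_\C$ is the hypersurface $s(t,A_1)=0$ in $\C\times M_m(\C)$.

Over $t\ne0$, this hypersurface is $\C^\times\times\SL_m(\C)$. It is also smooth along $t=0$, because $s(0,A_1)$ is the trace of $A_1$. The locus $t=0$ has codimension one in the hypersurface, so $\cX_\C$ is irreducible.

Let $H$ be the variety of pairs $(t,P)$, where
\[
P(w)=w^m+\sum_{j=1}^m(-1)^je_jw^{m-j},\qquad\sum_{j=1}^mt^{j-1}e_j=0.
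\]
It is an affine space with coordinates $t,e_2,\ldots,e_m$. The map $\cX_\C\to H$ given by $(t,A_1)\mapsto(t,\det(w-A_1))$ is a base change of the map in Theorem~\ref{thm:chevalley}. So it is (FRS).

Now consider the map
\[
(t,y_2,\ldots,y_m)\longmapsto\Bigl(t,\ w^m+\sum_{j=2}^my_jw^{m-j}\beta_j(tw)\Bigr).
\]
For $t\ne0$, the equation of $H$ says that $(-t)^mP(-1/t)=1$. Since $\beta_j(-1)=0$, the image lies in $H$ for $t\ne0$, and hence for all $t$. In the coordinates $e_2,\ldots,e_m$ the map is triangular, with constant nonzero diagonal entries $\pm\beta_j(0)$. It is therefore an isomorphism $\C^m\to H$. Substituting $x=1+tw$ in \eqref{eq:z} and dividing by $t^m$ gives, for $t\ne0$,
\[
\det(w-A_1)=w^m+\sum_{j=2}^my_jw^{m-j}\beta_j(tw).
\]
Thus this isomorphism identifies $\phi$ with $\cX_\C\to H$. So the $y_j$ are regular and $\phi$ is (FRS).

Finally, $\omega_\bG$ is a sum of regular multiples of products of $m^2-1$ differentials of linear coordinates on $D$. Modulo $dt$, each such differential pulls back under $\Psi$ to $t$ times a regular form. Hence $dt\wedge\Psi^*\omega_\bG$ is divisible by $t^{m^2-1}$.
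\end{proof}

\subsection{The finite places}
By Minkowski's bound, we can choose $0\ne t_0\in\fq$ such that
\begin{equation}\label{eq:t0}
Q\le|\N_{\F/\Q}(t_0)|\ll Q,\qquad\fq\subseteq N^{-1}t_0\cO_\F.
\end{equation}

\begin{proposition}\label{prop:finite}
There is a constant $C$, independent of $\fq$, $R$ and $f$, such that for every rational prime $p$,
\[
\prod_{\fp\mid p}\theta_\fp(f)\le C\,|\N_{\F/\Q}(t_0)|_p^{m(m-1)/2}.
\]
\end{proposition}

\begin{proof}
The map $\Psi$ identifies $C_f$ with a fibre of $\phi$ on which $t=t_0$, and $\phi$ is smooth along this fibre. We have
\[
dt\wedge dy_2\wedge\cdots\wedge dy_m=t^{-(m(m+1)/2-1)}\,dt\wedge\Psi^*(dz_2\wedge\cdots\wedge dz_m).
\]
Since $(m^2-1)-(m(m+1)/2-1)=m(m-1)/2$, it follows that on this fibre
\begin{equation}\label{eq:scaling}
\Psi^*\omega_f=\pm\,t_0^{m(m-1)/2}\,\omega/\phi.
\end{equation}
By \eqref{eq:t0}, a point of the support of $\Phi_\fp$ corresponds to a pair $(t_0,A)$ with $A\in N^{-1}\cO_\fp$.

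Apply Corollary~\ref{cor:fibres} to the restriction of scalars of $\phi$ from $\F$ to $\Q$, with coordinates given by a $\Z$-basis of $\cO_\F\times N^{-1}\cO$. Over $\C$, this morphism is a product of $d$ morphisms as in Lemma~\ref{lem:family}, so it is (FRS). The product of the conjugates of $\omega$ is a constant multiple of a regular form defined over $\Q$. The measure that this form induces on the $\Q_p$-points of a fibre is $\prod_{\fp\mid p}|\omega/\phi|_\fp$, up to a factor that depends only on $p$ and equals $1$ for $p\nmid\disc\F$. The corollary and \eqref{eq:scaling} now give the bound.
\end{proof}

At almost all primes we need the exact value. By Lemma~\ref{lem:gap}, $\K:=\E[x]/(f)$ is a field. By \eqref{eq:reciprocal}, conjugation on $\E$ extends to an involution of $\K$ with $x\mapsto x^{-1}$. Let $\K_0$ be its fixed field and $\chi$ the quadratic character of $\K/\K_0$. For a prime $\fp$ of $\F$, let
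\[
\lambda_\fp:=\Bigl(1-\frac{\eta(\fp)}{\N\fp}\Bigr)^{-1},\qquad
\mu_\fp:=\prod_{\mathfrak P\mid\fp}\Bigl(1-\frac{\chi(\mathfrak P)}{\N\mathfrak P}\Bigr)^{-1}
\]
be the Euler factors of $L(1,\eta)$ and $L(1,\chi)$ above $\fp$. Put $\lambda_v=\mu_v=1$ for $v\mid\infty$. Let $S$ be the set of rational primes dividing the nonzero integer
\[
B_f:=N\cdot|\N_{\F/\Q}(t_0)|\cdot\N_{\E/\Q}(\disc f).
\]

\begin{lemma}\label{lem:unramified}
Let $\fp$ lie above a prime outside $S$. Then the support of $\Phi_\fp$ meets exactly one $\bU(\F_\fp)$-orbit in $C_f(\F_\fp)$, and
\[
\lambda_\fp\mu_\fp^{-1}\theta_\fp(f)=\kappa_\fp.
\]
\end{lemma}

\begin{proof}
Here the support of $\Phi_\fp$ is the group of integral points of $\bG$, and $f$ is separable modulo $\fp$. So $C_f$ has a smooth model at $\fp$, on which $\omega_f$ generates the top-degree forms. Its reduction is a homogeneous space for $\bU$. The stabilizers are the norm-one tori of $\cO_\K/\fp\cO_\K$ over $\cO_{\K_0}/\fp\cO_{\K_0}$, which are connected and have $\N\fp^m\mu_\fp^{-1}$ rational points. By Lang's theorem and Hensel's lemma, the integral points of $C_f$ form one orbit under the integral points of $\bU$. Moreover,
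\[
\theta_\fp(f)=\frac{|C_f(k_\fp)|}{\N\fp^{m^2-m}}=\mu_\fp\,\frac{|\bU(k_\fp)|}{\N\fp^{m^2}}.
\]
The claim follows from \eqref{eq:orders}.
\end{proof}

\subsection{The infinite places}

\begin{proposition}\label{prop:infinite}
We have $\theta_{v_0}(f)\ll e^{nR}$, and $\theta_v(f)\ll1$ at the other infinite places.
\end{proposition}

\begin{proof}
Let $v\mid\infty$ and $G_v=\bG(\F_v)$. The set $C_f(\F_v)$ is a single conjugacy class of $G_v$. It contains an element $\gamma$ of the diagonal torus $T$, which we take in the form \eqref{eq:lox} if $v=v_0$. Let $\tau_1,\ldots,\tau_m$ be the eigenvalues of $\gamma$, and put $\Delta=\prod_{i<j}|\tau_i-\tau_j|$.

With respect to fixed Haar measures, the conjugation map $(T\backslash G_v)\times T\to G_v$ has Jacobian proportional to $|\det(1-\mathrm{Ad}\,\gamma)|=\Delta^2$, the determinant being taken on $\mathrm{Lie}(G_v)/\mathrm{Lie}(T)$. The restriction of $z$ to $T$ has Jacobian proportional to $\Delta$, by the Vandermonde identity for the elementary symmetric functions. Hence
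\begin{equation}\label{eq:weyl}
\theta_v(f)=c_v\,\Delta\int_{T\backslash G_v}\Phi_v(g^{-1}\gamma g)\,dg,
\end{equation}
where $c_v$ does not depend on $f$. If $v\ne v_0$, both $\Delta$ and the integral are bounded.

Let $v=v_0$ and $\ell=\ell(\gamma)$. Put $J=|\det(1-\mathrm{Ad}\,\gamma^{-1})|$, with the determinant taken on $\mathrm{Lie}(\cN)$. The roots in $\cN$ contribute $e^{2n\ell}J$ to $\Delta^2$, their negatives contribute $J$, and the remaining roots have modulus $1$ at $\gamma$. Thus $\Delta\ll e^{n\ell}J$.

The function $\Phi_{v_0}$ is invariant on both sides under the stabilizer of $o$, and $T$ is the product of $\{a_t:t\in\mathbb R\}$ and a compact group fixing $o$. By the Iwasawa decomposition, the integral in \eqref{eq:weyl} is a constant multiple of
\[
\int_\cN\Phi_{v_0}(\nu^{-1}\gamma\nu)\,d\nu=J^{-1}\int_\cN\Phi_{v_0}(a_\ell\nu)\,d\nu.
\]
The equality comes from the substitution $\nu\mapsto\gamma^{-1}\nu^{-1}\gamma\nu$, whose Jacobian is $J$. By \eqref{eq:horo}, the last integrand vanishes unless $|w|^2\ll e^{R-\ell}$ and $|z|\ll e^{R-\ell}$, where $\nu=\nu(w,z)$. This region has volume $O(e^{n(R-\ell)})$. Therefore
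\[
\theta_{v_0}(f)\ll e^{n\ell}J\cdot J^{-1}e^{n(R-\ell)}=e^{nR}.\qedhere
\]
\end{proof}

\section{Density}\label{sec:density}

\subsection{Main results}
For $x\in\HH$ and $R\ge0$, put
\[
P_\fq(x,R):=\bigl|\{\gamma\in\Gamma(\fq)\setminus\{1\}:\dist(x,\gamma x)\le R\}\bigr|.
\]

\begin{theorem}[Lattice point bound]\label{thm:count}
Let $\Gamma\subset\SU(n,1)$ be a lattice of division type, and let $\eps>0$. For all ideals $\fq$ with $Q=\N\fq>2^d$, all $x\in\HH$ and all $R\ge0$,
\[
P_\fq(x,R)\ll\frac{e^{(2n+\eps)R}}{Q^{n(n+2)}}\ll\frac{e^{(2n+\eps)R}}{V_\fq}.
\]
\end{theorem}

\begin{theorem}[Density hypothesis]\label{thm:density}
Let $\Gamma$, $\fq$ and $\eps$ be as in Theorem~\ref{thm:count}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Uniformly for $0\le s\le n$, the number of eigenvalues of the Laplacian of $M_\fq$ in $[0,n^2-s^2]$, counted with multiplicity, is $O(V_\fq^{1-s/n+\eps})$.
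\item Every irreducible unitary representation $\pi$ of $\SU(n,1)$ satisfies
\[
\mult(\pi,\Gamma(\fq))\ll V_\fq^{2/p(\pi)+\eps}.
\]
\end{enumerate}
\end{theorem}

\subsection{Proof strategy}
We sort the elements counted by $P_\fq(x,R)$ according to their characteristic polynomial. Proposition~\ref{prop:polynomials} bounds the number of polynomials. For a single polynomial, an average of the count is at most a class number factor multiplied by the local densities of Section~\ref{sec:local}. The two estimates multiply to the desired one:
\[
\underbrace{\frac{e^{nR}}{Q^{m(m+1)/2-1}}}_{\text{polynomials}}\ \cdot\
\underbrace{\frac{e^{(n+\eps)R}}{Q^{m(m-1)/2}}}_{\text{elements for each}}
=\frac{e^{(2n+\eps)R}}{Q^{m^2-1}}.
\]

\subsection{One characteristic polynomial}
Let $\Ad$ be the ring of adeles of $\F$. Give $\bU(\Ad)$ the Haar measure $dg=\prod_v\lambda_v|\omega_\bU|_v$, which converges by \eqref{eq:orders}. Put $\Phi=\prod_v\Phi_v$ and, for $f\in\cP(\fq,R)$,
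\[
I(f):=\int_{\bU(\F)\backslash\bU(\Ad)}\ \sum_{\gamma\in C_f(\F)}\Phi(g^{-1}\gamma g)\,dg.
\]

\begin{lemma}\label{lem:hasse}
Two elements of $C_f(\F)$ that are conjugate under $\bU(\F_v)$ for every $v$ are conjugate under $\bU(\F)$.
\end{lemma}

\begin{proof}
Call the elements $\gamma$ and $\gamma'$, and identify $\K$ with $\E[\gamma]$, a maximal subfield of $D$. By the Skolem--Noether theorem, $\gamma'=b\gamma b^{-1}$ for some $b\in D^\times$. Since $\gamma$ and $\gamma'$ are unitary, $b^*b$ commutes with $\gamma$. It is fixed by $*$, so it lies in $\K_0^\times$. The elements that conjugate $\gamma$ to $\gamma'$ are the $bc$ with $c\in\K^\times$, and one of them is unitary exactly when $b^*b$ is a norm from $\K$. The same criterion holds over each $\F_v$. Now apply the Hasse norm theorem to the quadratic extension $\K/\K_0$.
\end{proof}

\begin{proposition}\label{prop:one}
For every $f\in\cP(\fq,R)$,
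\[
I(f)\ll\frac{e^{(n+\eps)R}}{Q^{m(m-1)/2}}.
\]
\end{proposition}

\begin{proof}
Let $\gamma\in C_f(\F)$. Its centralizer $\bT_\gamma$ in $\bU$ is the restriction of scalars to $\F$ of the norm-one torus of $\K/\K_0$. The orbit map is an isomorphism $\bT_\gamma\backslash\bU\cong C_f$ over $\F$. Let $\omega_\gamma$ be the invariant form on $\bT_\gamma$, defined over $\F$, for which $\omega_\bU/\omega_\gamma$ corresponds to $\omega_f$.

Give $\bT_\gamma(\Ad)$ the measure $\prod_v\mu_v|\omega_\gamma|_v$. By definition, the Tamagawa measure is obtained from it by dividing by $|\disc\F|^{m/2}L(1,\chi)$. The Tamagawa number of this torus is $2$ \cite{Ono}. Hence
\[
\vol\bigl(\bT_\gamma(\F)\backslash\bT_\gamma(\Ad)\bigr)=2\,|\disc\F|^{m/2}L(1,\chi).
\]
The integrand of $I(f)$ is nonnegative, so we may unfold it to obtain
\[
I(f)=2\,|\disc\F|^{m/2}L(1,\chi)\sum_{[\gamma]}\ \prod_v\lambda_v\mu_v^{-1}\int_{O_v(\gamma)}\Phi_v\,|\omega_f|_v.
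\]
Here $[\gamma]$ runs through the $\bU(\F)$-orbits in $C_f(\F)$, and $O_v(\gamma)$ is the $\bU(\F_v)$-orbit of $\gamma$.

By Lemma~\ref{lem:hasse}, different classes $[\gamma]$ give different families $(O_v(\gamma))_v$. By Lemma~\ref{lem:unramified}, at a prime not above $S$ only one orbit contributes, and its contribution is $\kappa_\fp$. At the remaining finitely many places we enlarge the sum to all families of local orbits. This gives
\[
I(f)\ll L(1,\chi)\prod_{v\mid\infty}\theta_v(f)\ \prod_{p\in S}\prod_{\fp\mid p}\lambda_\fp\mu_\fp^{-1}\theta_\fp(f).
\]
The factors $\lambda_\fp\mu_\fp^{-1}$ are at most $2^{m+1}$, and $S$ contains every prime dividing $\N_{\F/\Q}(t_0)$. Propositions~\ref{prop:finite} and~\ref{prop:infinite} and \eqref{eq:t0} therefore yield
\[
I(f)\ll L(1,\chi)\,C_1^{|S|}\,e^{nR}\,Q^{-m(m-1)/2}
\]
for a constant $C_1$ depending only on $\Gamma$.

The coefficients of $f$ are $O(e^R)$ at every infinite place, and $Q\ll e^R$ by Lemma~\ref{lem:gap}. So $B_f\ll e^{C_2R}$ for a constant $C_2$. The divisor bound gives $C_1^{|S|}\ll e^{\eps R}$. Also $|\disc\K|\le|\disc\E|^m\,\N_{\E/\Q}(\disc f)\ll e^{C_2R}$. As $\K$ has fixed degree and $\chi$ is nontrivial, the standard bound $L(1,\chi)\ll|\disc\K|^\eps$ applies. Renaming $\eps$ completes the proof.
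\end{proof}

\subsection{The lattice point bound}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The subgroup $\Gamma(\fq)$ is normal in $\Gamma$, so $P_\fq(x,R)$ depends only on the $\Gamma$-orbit of $x$. By cocompactness there is a constant $c$, depending only on $\Gamma$, such that $P_\fq(x,R)\le P_\fq(o,R+c)$. It is thus enough to treat $x=o$.

Choose an open neighbourhood $\Omega$ of $1$ in $\bU(\Ad)$, independent of $\fq$ and $R$, which injects into $\bU(\F)\backslash\bU(\Ad)$. We may assume that every $g\in\Omega$ satisfies $g_\fp\in\cO_\fp^\times$ for all $\fp$, and $\dist(o,g_{v_0}o)\le1$.

Form $\Phi$ and $I(f)$ with radius $R+2$. If $\gamma$ is counted by $P_\fq(o,R)$, then $f_\gamma\in\cP(\fq,R+2)$, and $\Phi(g^{-1}\gamma g)=1$ for all $g\in\Omega$. Therefore, by Propositions~\ref{prop:polynomials} and~\ref{prop:one},
\[
\vol(\Omega)\,P_\fq(o,R)\le\sum_{f\in\cP(\fq,R+2)}I(f)
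\ll\frac{e^{nR}}{Q^{m(m+1)/2-1}}\cdot\frac{e^{(n+\eps)R}}{Q^{m(m-1)/2}}
=\frac{e^{(2n+\eps)R}}{Q^{m^2-1}}.
\]
The second inequality of the theorem is Lemma~\ref{lem:volume}.
\end{proof}

\subsection{Spectral consequences}
The passage from counting to multiplicities is due to Sarnak and Xue. We give their argument for the Laplacian, where uniformity in $s$ is needed.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
(i) Choose $r\ge1$ with $e^{2nr}\asymp V_\fq$. Integration over balls of radius $r$ defines a self-adjoint operator on $L^2(M_\fq)$ that commutes with the Laplacian. The square of its Hilbert--Schmidt norm is
\[
\Sigma=\int_{M_\fq}\ \sum_{\gamma\in\Gamma(\fq)}\vol\bigl(B(x,r)\cap B(\gamma x,r)\bigr)\,dx.
\]
Only the $\gamma$ with $\dist(x,\gamma x)\le2r$ contribute. By Lemma~\ref{lem:balls}(i) and Theorem~\ref{thm:count}, the integrand is
\[
\ll e^{2nr}\Bigl(1+\sum_{0\le k\le2r}e^{-nk}P_\fq(x,k+1)\Bigr)
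\ll e^{2nr}\Bigl(1+\frac{e^{2(n+\eps)r}}{V_\fq}\Bigr)
\ll V_\fq^{1+\eps}.
\]
Hence $\Sigma\ll V_\fq^{2+\eps}$.

An eigenvalue in $[0,n^2-s^2]$ has the form $n^2-s'^2$ with $s\le s'\le n$. By Lemma~\ref{lem:balls}(ii), it contributes
\[
h_r(s')^2\gg e^{2(n+s)r}\asymp V_\fq^{1+s/n}
\]
to $\Sigma$. All other contributions are nonnegative, so there are $O(V_\fq^{1-s/n+\eps})$ such eigenvalues.

(ii) By \cite[Theorem 3]{SX}, for congruence subgroups of a cocompact lattice in a group of real rank one, the counting bound \eqref{eq:SX-count} implies the multiplicity bound \eqref{eq:SX-mult}; see also \cite{GK}. Theorem~\ref{thm:count} gives \eqref{eq:SX-count}, since the identity contributes $1\le e^{nR}$.
\end{proof}

\begin{remark}\label{rem:limits}
The remaining arithmetic lattices in $\SU(n,1)$ come from simple algebras that are not division algebras. There $\Nrd(\gamma-1)$ can vanish for $\gamma\ne1$, so Lemma~\ref{lem:gap} fails and non-regular conjugacy classes contribute to the count. We have not bounded these contributions, and we make no claim about \eqref{eq:SX-count} or \eqref{eq:SX-mult} for such lattices. For fixed $n$, we also leave open the best systolic constant among all closed complex hyperbolic $n$-manifolds. Theorem~\ref{thm:systole} places it between $\frac{n+1}{n(n+2)}$ and $\frac1n$.
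\end{remark}

\end{document}
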